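\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\underline}
\newcommand{\J}{\mathbf{J}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}

\title[Local horizons and inextendibility under the NEC]{Optimal transport, local horizons, and inextendibility under the null energy condition}
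\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Weak null singularities, the kind found at the Cauchy horizon of a perturbed black hole, can be crossed by a continuous Lorentzian metric. We prove that no such metric is, near the crossing point, a uniform limit of smooth metrics satisfying the null energy condition. No symmetry, field equation or derivative bound is imposed on the extension. The threshold is sharp: it is the square integrability of the null second fundamental form.
The main tool is a local area theorem whose constants depend only on the $C^0$-distance from Minkowski space. It comes from a transport problem in which the null hypersurface is the unknown.
As applications we obtain the inextendibility, in this class, of Luk's vacuum singularities, of the Cauchy horizons of generic charged spherical black holes, and of singularities that are strong in the sense of Kr\'olak. We also obtain a necessary condition for crossing the Cauchy horizon of a perturbed Kerr black hole.
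\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The null energy condition (NEC) asks that $\Ric(V,V)\geq0$ for every null vector $V$. Penrose~\cite{Pen} showed that it forces geodesic incompleteness in gravitational collapse. His theorem does not say whether the incomplete spacetime can be continued, which is the subject of the strong cosmic censorship conjecture. For continuous metrics the answer is known to be disappointing: Dafermos--Luk~\cite{DL} proved that the interior of a perturbed rotating black hole extends continuously across a Cauchy horizon. An inextendibility theorem at such a horizon must therefore ask more of the extension than continuity, and so far one has asked for derivatives.

The aim of this paper is to ask for the null energy condition instead, in a form that makes sense for continuous metrics, and to show that this is enough. We begin with some context.

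\subsection*{Background on the non-smooth NEC and on inextendibility}

The NEC was characterized through optimal transport by McCann~\cite{McC24}, Ketterer~\cite{Ket} and Cavalletti--Manini--Mondino~\cite{CMM}. The last paper is our starting point. It transports diffuse measures along a given null hypersurface, endowed with a rigged measure, and proves stability under $C^1$-convergence of the metrics. Its stated purpose is an energy condition which survives in non-smooth limits and has applications there. The sequel~\cite{CMM2} obtains synthetic versions of the area theorem and of Penrose's theorem; there the affine parameter and the measure on the hypersurface are part of the data. Timelike Ricci bounds under $C^0$-limits are studied by Mondino--Ryborz--S\"amann~\cite{MRS}.

A \emph{weak null singularity} is a null boundary to which the metric extends continuously, while the null second fundamental form $\chi$ of the transversal null hypersurfaces fails to be square integrable. Luk~\cite{Luk} constructed stable vacuum examples without symmetry, and Luk--Oh~\cite{LO1,LO2} showed that they occur generically in a spherically symmetric model. Sbierski~\cite{Sb22,Sb24} proved Lipschitz inextendibility, and Gurriaran~\cite{Gur} and Luk--Sbierski~\cite{LS} verified his criterion inside rotating black holes. Christodoulou's form of the conjecture~\cite{Chr} concerns extensions of class $C^0\cap W^{1,2}_{loc}$. Spherically symmetric extensions of class $C^0\cap W^{1,s}_{loc}$, $s>1$, are excluded by Cameron--Sbierski~\cite{CS2}, and the preprint~\cite{OAI} states Christodoulou's form for generic data near Kerr. All these results assume that the extended metric has a derivative. Inextendibility under synthetic \emph{sectional} curvature bounds is studied in~\cite{GKS,BHS}.

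In the physics literature, Burko~\cite{Bur} pointed out that the expansion diverges at such a horizon, and discussed how a flux of negative energy might regularize it. Our main theorem shows that a violation of the NEC cannot be avoided.

\subsection*{Challenges}

The usual consequences of the NEC are derived from the Raychaudhuri equation. Under uniform convergence of metrics none of its ingredients converges: affine parameters, Jacobi fields and expansions may all behave arbitrarily. In particular, a hypersurface with positive expansion for the limit metric says nothing about the approximating ones. We have to construct expanding null hypersurfaces at a fixed scale with no information on the derivatives of the metric, and then express their expansion in a way that passes to the limit.

A second difficulty is that an extension comes with its own coordinates. These need not be related in any differentiable way to the double null coordinates in which the singularity is described~\cite{CS1}.

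\subsection*{Main results}
We give simplified statements here; the precise ones are in the body of the paper.

\subsubsection*{\textbf{The $\NC^0$ condition and local horizons}}
The following definition is modelled on Gromov's approach to lower scalar curvature bounds~\cite{Gro}.

\begin{definition}\label{D:NC0}
A continuous Lorentzian metric satisfies $\NC^0$ at a point $z$ if, on some neighbourhood of $z$, it is the uniform limit of smooth Lorentzian metrics satisfying the NEC.
\end{definition}

The condition involves the metric only. It holds for uniform limits of vacuum metrics, however oscillatory, and for uniform limits of smooth metrics with timelike Ricci curvature bounded below. It also holds for $C^2$ metrics satisfying the NEC: a small conformal change makes the inequality strict near $z$, and one can then mollify.

\begin{theorem}[Local horizons]\label{T:A}
For every $\sigma\in(0,1/2)$ there are $\eps,R_0>0$, depending only on $\sigma$ and the dimension, with the following property. Let $g$ be $\eps$-close in $C^0$ to the Minkowski metric on the ball of radius $R_0$, and let it be a uniform limit there of smooth metrics satisfying the NEC. Then over the unit ball there is an achronal graph $\{t=\varphi(x)\}$, ruled by causal curves, such that
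\[
|\varphi(x)-x_1|\leq\sigma\qquad\text{and}\qquad \Box_g\mathbf 1_{\{t<\varphi\}}\geq0\quad\text{in the sense of distributions.}
\]
\end{theorem}

The last inequality says that the rigged measure does not decrease along the generators. In other words, the graph obeys Hawking's area theorem. See Theorem~\ref{T:horizon}.

\subsubsection*{\textbf{Inextendibility of weak null singularities}}
The next theorem is the main result of the paper; see Theorem~\ref{T:main}.

\begin{theorem}\label{T:B}
Let a globally hyperbolic spacetime satisfying the NEC have a null boundary $\{v=0\}$ in a double null gauge, with the upper bounds \textup{(W1)--(W3)} of Section~\ref{SS:setting}. Suppose that a continuous extension crosses this boundary at a point $q$ and satisfies $\NC^0$ there. Then $|\chi|^2+\Ric(\ell,\ell)$ is integrable near $q$, where $\ell$ is the null generator transversal to the boundary.
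\end{theorem}

Thus a weak null singularity has no continuous extension satisfying $\NC^0$. Put differently, if smooth metrics converge uniformly to a continuous extension, then in any neighbourhood of the crossing point all but finitely many of them violate the NEC. Example~\ref{E:wave} shows that the exponent $2$ is sharp.

\subsubsection*{\textbf{From focusing to inextendibility}}
Theorem~\ref{T:A} also gives a criterion which needs no gauge and no upper bounds; see Theorem~\ref{T:focus}.

\begin{theorem}\label{T:C}
If a continuous extension of a globally hyperbolic spacetime satisfies $\NC^0$ at a future boundary point, then some null geodesic reaches the boundary, and the light cone of its initial point has non-negative expansion all along it.
\end{theorem}

This excludes singularities along which all light cones reconverge, that is, those which are strong in the sense of Kr\'olak~\cite{Kro}.

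\subsubsection*{\textbf{Applications}}
Theorem~\ref{T:B} applies to Luk's vacuum singularities (Corollary~\ref{C:Luk}) and to the Cauchy horizons of the generic solutions of Luk--Oh (Corollary~\ref{C:LO}). In neither case is any symmetry required of the extension. For the rotating black holes of~\cite{DL}, it shows that a crossing is possible only where $\chi$ decays exponentially in advanced time (Corollary~\ref{C:Kerr}). We expect that the lower bounds of~\cite{Gur,LS} rule this out, but we do not prove it. We also do not know how $\NC^0$ compares with the conditions of~\cite{McC24,CMM2} for continuous metrics.

\subsection*{Plan of the paper}
Section~\ref{S:prelim} fixes the notation. Section~\ref{S:OT} solves the transport problem, and Section~\ref{S:horizon} deduces Theorem~\ref{T:A}. Theorems~\ref{T:C} and~\ref{T:B} are proved in Sections~\ref{S:focus} and~\ref{S:wns}. Section~\ref{S:appl} contains the applications.

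\section{Conventions and preliminaries}\label{S:prelim}

\subsection{General facts}
Spacetimes are time-oriented, have dimension $n\geq3$ and signature $(-+\dots+)$, and we put $m:=n-2$. Metrics are smooth unless they are called continuous. Causal curves are future-directed and locally Lipschitz; timelike curves are also piecewise $C^1$.

Let $c$ be an affinely parameterized generator of a null hypersurface. Denote by $\chi$ the null second fundamental form on $\dot c^\perp/\dot c$, by $\theta$ its trace, by $a$ the area element of the cross-sections, and put $\alpha:=R(\,\cdot\,,\dot c)\dot c$. Then
\begin{equation}\label{eq:Ray}
\chi'+\chi^2+\alpha=0,\qquad \theta'=-|\chi|^2-\Ric(\dot c,\dot c),\qquad \theta=(\log a)'.
\end{equation}

Points of $\R^n$ are written $(t,x)$, with $x=(x_1,y)\in\R\times\R^m$. The balls of radius $r$ about the origin in $\R^n$, $\R^{n-1}$ and $\R^m$ are $\B_r$, $B_r$ and $B^m_r$, and $Q_r:=(-2r,2r)\times B_r$. Lebesgue measure is denoted by $|\cdot|$.

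Let $g_0$ be the Minkowski metric and $0<\eps\leq1/10$. A continuous metric is \emph{$\eps$-flat} on a subset of $\R^n$ if $\partial_t$ is future-directed and $|g(V,V')-g_0(V,V')|\leq\eps|V||V'|$ there. With $\kappa:=1+2\eps$, the vector $(1,\xi)$ is then timelike if $|\xi|<1/\kappa$ and spacelike if $|\xi|>\kappa$.

A chart is \emph{centred} at $z$ if $z=0$, $g(0)=g_0$ and $\partial_t$ is future-directed. In such a chart, given $\eps$ and $R$, the metric is $\eps$-flat on $\B_{Rr}$ for all small $r$.

\subsection{Achronal graphs and the rigged measure}
Let $g$ be continuous and $\eps$-flat on $Q_r$, and let $H=\{t=\varphi(x)\}\subset Q_r$ be a Lipschitz graph over $B_r$. Put
\[
w:=\varphi(x)-t,\qquad L:=\nabla w,\qquad \vol_L:=\sqrt{|\det g|}\,\de x\ \text{ on }H,\qquad F:=\mathbf 1_{\{w>0\}}.
\]
For a smooth null hypersurface, $\vol_L$ is the rigged measure associated with $L$, as in~\cite{CMM}. If $H$ is achronal, then $\de w(V)\leq0$ for future causal $V$ at every point of differentiability, so $L$ is future causal. The derivative of $F$ is a measure, and for $\psi\in C^1_c(Q_r)$
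\begin{equation}\label{eq:dF}
\int g^{-1}(\de\psi,\de F)\,\de\vol_g=\int_HL\psi\,\de\vol_L .
\end{equation}

\begin{definition}\label{D:horizon}
The graph $H$ is a \emph{local horizon} in $Q_r$ if:
\begin{enumerate}[label=(H\arabic*)]
\item $H$ is achronal in $Q_r$;
\item from each point of $H$ starts a causal curve in $H$ which leaves every compact subset of $Q_r$;
\item $\int_HL\psi\,\de\vol_L\leq0$ for every non-negative $\psi\in C_c^1(Q_r)$.
\end{enumerate}
\end{definition}

By~\eqref{eq:dF}, (H3) means $\Box_gF\geq0$. A divergence form of the area theorem for non-smooth horizons in smooth spacetimes is due to Minguzzi~\cite{Min}. The point of (H3) is that it contains no derivative of $g$.

Let $\J[\varphi](x)\in\R^{n-1}$ be the spatial part of $\sqrt{|\det g|}\,L$ at $(\varphi(x),x)$. It has the form
\begin{equation}\label{eq:J}
\J[\varphi]=A(x,\varphi)\nabla\varphi+\mathbf b(x,\varphi),\qquad A^{ij}=\sqrt{|\det g|}\,g^{ij},
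\end{equation}
and $A$ is positive definite because $\partial_t$ is timelike.

\begin{lemma}\label{L:div}
Let $g$ be smooth and $\varphi\in C^2$. Suppose that the restriction of $g(L,L)$ to $H$ vanishes at a point, together with its differential. At that point $\Hess w$ descends to $L^\perp/L$, and its trace $\theta$ satisfies $\dive\J[\varphi]=\sqrt{|\det g|}\,\theta$.
\end{lemma}

\begin{proof}
We have $2\Hess w(L,V)=V(g(L,L))$, which vanishes for $V\in L^\perp=TH$. This gives the first claim. Since $g(L,\partial_t)=-1$, it also gives $\Box w=\theta-2\Hess w(L,\partial_t)$. The components of $\de w$ do not depend on $t$, so the chain rule yields
\[
\dive\J[\varphi]=\sqrt{|\det g|}\,\Box w+\partial_t\big(\sqrt{|\det g|}\,g(L,L)\big)=\sqrt{|\det g|}\,\big(\Box w+2\Hess w(L,\partial_t)\big).\qedhere
\]
\end{proof}

\begin{lemma}[Comparison]\label{L:comp}
Let $H$ be a local horizon, and let $g$ be smooth near $p=(\varphi(x_0),x_0)$. Let $\{t=\bar\varphi\}$ be a smooth null hypersurface through $p$, with $\bar\varphi\geq\varphi$ near $x_0$. Then its expansion at $p$ is non-negative.
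\end{lemma}

\begin{proof}
Suppose not, and put $\varphi_\delta:=\bar\varphi+|x-x_0|^4-\delta$. By Lemma~\ref{L:div}, $\dive\J[\varphi_\delta]\leq-c_0<0$ on a fixed small ball about $x_0$, for all small $\delta>0$. On this ball $\psi:=(\varphi-\varphi_\delta)_+$ is Lipschitz, compactly supported and non-zero, and $\psi\leq\delta$. Using (H3) with test functions which do not depend on $t$ near $H$, we get
\[
\int(\J[\varphi]-\J[\varphi_\delta])\cdot\nabla\psi\,\de x\leq-c_0\int\psi\,\de x .
\]
By~\eqref{eq:J}, the integrand on the left is at least $c_1|\nabla\psi|^2-C\psi|\nabla\psi|\geq-C'\delta\psi$. This is a contradiction for small $\delta$.
\end{proof}

\subsection{Continuous extensions}
A \emph{continuous extension} of $(M,g)$ is a spacetime $\tM$ with a continuous metric, in which $M$ is smoothly and isometrically embedded as an open subset, with the same time orientation. The extended metric is still called $g$. The \emph{future boundary} $\partial^+M$ consists of the points $\beta(0)\notin M$, where $\beta:[-1,0]\to\tM$ is a smooth timelike curve with $\beta([-1,0))\subset M$.

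\begin{lemma}\label{L:chart}
Let $M$ be globally hyperbolic and $z\in\partial^+M$. There are a neighbourhood $U$ of $z$ in $\tM$ and an open set $D\subset U\cap M$ such that:
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item $\Gamma:=\partial D\cap U$ is a Lipschitz hypersurface through $z$, contained in $\partial^+M$, and $D$ lies on one side of it;
\item a causal curve in $U$ which ends in $D$ is contained in $D$;
\item a timelike curve in $U$ which ends on $\Gamma$ lies in $D$, except for its endpoint.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\cite[Proposition~2.2]{Sb18}, there is a chart $U$ about $z$, as close to Minkowskian as we wish, containing an achronal Lipschitz graph $\Gamma\subset\partial^+M$ through $z$, such that the region $D$ below $\Gamma$ lies in $M$. This gives (D1), and also (D2) for timelike curves.

Let a causal curve end at $p_1\in D$, and suppose that it has a last point $z'$ outside $D$. Then $z'\in\Gamma$. Take $p_0$ slightly below $z'$. The segments from $p_0$ to the points of the curve just after $z'$ are timelike, so they lie in $D$. These points therefore belong to the compact set $J_M^+(p_0)\cap J_M^-(p_1)$. Hence $z'\in M$, which is false. This proves (D2).

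For (D3), the chronological future in $U$ of a non-final point of the curve is open and meets $\Gamma$. So it meets $D$, and (D2) applies.
\end{proof}

\section{Optimal transport along an unknown null hypersurface}\label{S:OT}

In~\cite{CMM} the null hypersurface is given, and one transports measures along it. Here we prescribe how light is to be distributed, and look for the hypersurface. The NEC is not used in this section.

Let $g$ be smooth and $\eps$-flat on all of $\R^n$. It is then globally hyperbolic. For $R>0$, a point $z\in\{t=R\}$ and a compact set $K\subset\{t=R\}$, put
\[
G(x,z):=\max\{t:(t,x)\in J^-(z)\},\qquad\varphi_K(x):=\max_{z\in K}G(x,z).
\]
The function $G$ is continuous, and it is $\kappa$-Lipschitz in $x$. The graph $H_K$ of $\varphi_K$ is the achronal boundary $\partial J^-(K)$. Each of its points with $t<R$ is joined to $K$ by a causal curve. Every such curve is a null geodesic contained in $H_K$, and we call it a \emph{generator}.

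Suppose that $\varphi_K(x)<R$ and that $\varphi_K$ is differentiable at $x$. The initial velocity of a generator from $(\varphi_K(x),x)$ is null and orthogonal to the causal vector $L$, so it is parallel to $L$. Hence $L$ is null, and the generator and its endpoint $z\in K$ are unique. Let $Y_K(x)\in\R^m$ be the $y$-coordinate of this endpoint. The map $Y_K$ is defined almost everywhere on $\{\varphi_K<R\}$.

\begin{theorem}\label{T:OT}
Given $\rho>0$ and $\sigma\in(0,1/2)$, there are $R\geq10$ and $\eps>0$ such that, for every smooth $\eps$-flat metric on $\R^n$, some compact set $K\subset\{t=R\}$ satisfies
\begin{equation}\label{eq:OT}
|\varphi_K-x_1|\leq\sigma\ \text{ on }B_3,\qquad (Y_K)_\sharp\frac{\de x\llcorner B_3}{|B_3|}=\frac{\de y\llcorner B^m_\rho}{|B^m_\rho|}.
\end{equation}
\end{theorem}

In the language of~\cite{CMM}, a diffuse measure on $H_K$ is null connected along $H_K$ to a measure on $K$ with prescribed projection. The problem is of the same type as the reflector problem and generated Jacobian equations~\cite{CO,Tru}, and we use the discrete approximation customary there. As $G$ need not be monotone in the height of the target, we solve the discrete problem by a fixed point argument.

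\begin{proof}
For $h\in[0,1]$ and $|y|\leq\rho$, let $z(h,y):=(R,R+h,y)$. For $x\in B_3$, the distance $d$ from $x$ to $(R+h,y)$ is $R+h-x_1+O(R^{-1})$. Moreover $R-\kappa d\leq G(x,z(h,y))\leq R-d/\kappa$. Choosing first $R$ and then $\eps$, we obtain
\begin{equation}\label{eq:G}
|G(x,z(h,y))-x_1+h|\leq\sigma\qquad\text{on }B_3 .
\end{equation}

Fix distinct points $y_1,\dots,y_k\in B^m_\rho$. For $h\in[0,1]^k$, let $K(h):=\{z(h_i,y_i):1\leq i\leq k\}$, and let $\mu_i(h)$ be the proportion of $B_3$ on which $Y_{K(h)}=y_i$. The maximum defining $\varphi_{K(h)}$ is attained only once at almost every point. So $\sum_i\mu_i=1$, and each $\mu_i$ is continuous by dominated convergence. Define
\[
\lambda(h):=\min_i\big(h_i+\mu_i(h)\big),\qquad T_i(h):=\min\{1,\;h_i+\mu_i(h)-\lambda(h)\}.
\]
By Brouwer's theorem, $T:[0,1]^k\to[0,1]^k$ has a fixed point $h$. It satisfies $\min_ih_i=0$, so~\eqref{eq:G} gives $|\varphi_{K(h)}-x_1|\leq\sigma$ on $B_3$.

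If $h_i<1$, then $\mu_i=\lambda$. If $h_i=1$, then $G(\,\cdot\,,z(h_i,y_i))\leq x_1-1+\sigma<\varphi_{K(h)}$, so $\mu_i=0$, and $T_i(h)=1$ forces $\lambda\leq0$. Were this second case to occur, all the $\mu_i$ would vanish. Therefore $\mu_i=1/k$ for every $i$.

Now let $k\to\infty$, with $\frac1k\sum_i\delta_{y_i}$ converging weakly to the uniform probability measure on $B_\rho^m$. A subsequence of the resulting sets $K_k$ converges in the Hausdorff distance to a compact set $K$, and $\varphi_{K_k}\to\varphi_K$ uniformly on $B_3$. At a point where all these functions are differentiable, the maximizers for $K_k$ converge to the unique maximizer for $K$. So $Y_{K_k}\to Y_K$ almost everywhere, and~\eqref{eq:OT} follows.
\end{proof}

\section{Local horizons under the null energy condition}\label{S:horizon}

\subsection{The smooth case}
The idea is to spread the light over a large target. A tube of generators which starts to contract keeps contracting, by the NEC, so it cannot illuminate the area assigned to it.

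\begin{proposition}\label{P:smooth}
Given $\sigma\in(0,1/2)$, there are $R_0,\eps>0$, depending only on $n$ and $\sigma$, such that every smooth metric which is $\eps$-flat and satisfies the NEC on $\B_{R_0}$ has a $2$-Lipschitz local horizon $\{t=\varphi\}$ in $Q_1$ with $|\varphi-x_1|\leq\sigma$.
\end{proposition}

\begin{proof}
Choose $\rho$ with $|B^m_\rho|>4|B_3|$, take $R$ and $\eps$ from Theorem~\ref{T:OT}, and put $R_0:=5R$. Below we decrease $\eps$ in terms of $n$ only. Interpolating with $g_0$ outside $\B_{4R}$, we may assume that $g$ is $\eps$-flat on $\R^n$ and satisfies the NEC on $\B_{4R}$.

Let $K$ be given by Theorem~\ref{T:OT}, and put $\varphi:=\varphi_K$. The generators starting over $B_3$ stay in $\B_{4R}$. Conditions (H1) and (H2) hold by construction, so it remains to prove (H3).

\smallskip\noindent
\textbf{Step 1.} Reduction to a pointwise inequality.

An achronal hypersurface ruled by future-inextendible null geodesics is semiconvex~\cite[Theorem~2.2]{CDGH}. Applying this in $\{t<R\}$, we see that $\varphi$ is locally semiconvex on $B_3$. By Alexandrov's theorem and its Lusin-type form~\cite{Alb}, $B_1$ is covered, up to a null set, by countably many compact sets on each of which $\varphi$ agrees with a $C^2$ function $\tilde\varphi$.

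At almost every point of such a set, $\varphi$ has the same second-order Taylor expansion as $\tilde\varphi$. At almost every point $\tilde\varphi$ also satisfies the hypothesis of Lemma~\ref{L:div}, because $L$ is null almost everywhere. This defines $\theta$ almost everywhere.

By~\eqref{eq:J}, $\dive\J[\varphi]$ is a measure. Its absolutely continuous part is $\sqrt{|\det g|}\,\theta$. Its singular part is the contraction of $A$ with the singular part of $D^2\varphi$, so it is non-negative. Since $L$ is tangent to the graph almost everywhere,
\[
\int_HL\psi\,\de\vol_L=\int\J[\varphi]\cdot\nabla\big[\psi(\varphi(x),x)\big]\,\de x .
\]
It therefore suffices to show that $\theta\geq0$ almost everywhere in $B_1$.

\smallskip\noindent
\textbf{Step 2.} A contracting tube.

Suppose the contrary. Then there are a function $\tilde\varphi$ as above and a compact set $E\subset B_1$ of positive measure, at all points of which the properties of Step~1 hold and $\theta<0$. As $L$ is null, $\nabla\tilde\varphi\neq0$ on $E$. By the coarea formula, there is $t_0$ such that
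\[
E_0:=\{(t_0,x):x\in E,\ \tilde\varphi(x)=t_0\}
\]
has positive $m$-dimensional measure.

Near $E_0$, the set $\Sigma:=\{t=t_0=\tilde\varphi(x)\}$ is a spacelike $C^2$ submanifold of codimension two. After shrinking $E_0$, there is a $C^1$ null normal field along $\Sigma$ which equals $L$ on $E_0$. At points of $E_0$, the corresponding second fundamental form $\chi_\Sigma$ is the restriction of $\Hess(\tilde\varphi-t)$, so its trace is $\theta<0$.

Let $\Psi(\xi,t)$ be the point at time $t$ of the normal null geodesic from $\xi\in\Sigma$. The map $\Psi$ is $C^1$, and for $\xi\in E_0$ the curve $\Psi(\xi,\cdot)$ is the generator from $\xi$.

We claim that this generator has no focal point of $\Sigma$ with $t<R$. Fix $t_1\in(t_0,R)$. The generator is achronal beyond $t_1$, so no point of the segment $[t_0,t_1)$ is conjugate to $\Psi(\xi,t_1)$. The past light cone of $\Psi(\xi,t_1)$ is thus a smooth null hypersurface along this segment. It lies in $J^-(K)$, so it touches $H_K$ from below at $\xi$. Hence its second fundamental form at $\xi$ is at most $\chi_\Sigma$.

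The Riccati equation in~\eqref{eq:Ray} preserves this inequality to the future~\cite{EH}. So the solution starting from $\chi_\Sigma$ is bounded below on compact subintervals of $[t_0,t_1)$. It is bounded above because $\chi'\leq-\alpha$. This proves the claim.

Let $a(\xi,t)$ be the Jacobian of $\Psi(\cdot,t)$ with respect to the areas induced by $g$. By the claim, \eqref{eq:Ray} and the NEC,
\begin{equation}\label{eq:contract}
a(\xi,t)>0\quad\text{and}\quad a(\xi,t)\geq a(\xi,R),\qquad\text{for }\xi\in E_0,\ t\in[t_0,R).
\end{equation}

\smallskip\noindent
\textbf{Step 3.} Comparison of volumes.

Let $\mathcal T\subset B_3$ be the spatial projection of $\Psi(E_0\times[t_0,t_0+1])$. This parameterization of $\mathcal T$ is injective. Indeed, $H_K$ is a graph, and two distinct generators meeting before time $R$ would give a broken null geodesic from a point of $H_K$ to $K$, against achronality.

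The vector $\partial_t\Psi$ is null and orthogonal to $\partial_\xi\Psi$. Computing the Gram determinant of $(\partial_t,\partial_t\Psi,\partial_\xi\Psi)$, we find that the Jacobian of the parameterization is
\[
|\det g|^{-1/2}\,|g(\partial_t,\partial_t\Psi)|\,a\geq a/2,
\]
provided $\eps$ is small. The area formula and~\eqref{eq:contract} give
\[
|\mathcal T|>0,\qquad|\mathcal T|\geq\frac12\int_{E_0}a(\cdot,R).
\]

Let $\Lambda\subset\R^m$ be the set of $y$-coordinates of the points of $\Psi(E_0,R)$. On $\{t=R\}$ the metric is at least $1-\eps$ times the Euclidean one. So, for $\eps$ small, $|\Lambda|\leq2\int_{E_0}a(\cdot,R)\leq4|\mathcal T|$. Finally $Y_K\in\Lambda$ almost everywhere on $\mathcal T$, and~\eqref{eq:OT} yields
\[
|\mathcal T|\leq\frac{|B_3|}{|B_\rho^m|}\,|\Lambda|\leq\frac{4|B_3|}{|B^m_\rho|}\,|\mathcal T|<|\mathcal T| .
\]
This contradiction completes the proof.
\end{proof}

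\subsection{Stability}

\begin{theorem}\label{T:horizon}
Let $\sigma,R_0,\eps$ be as in Proposition~\ref{P:smooth}, and let $r>0$. Let $g$ be continuous and $(\eps/2)$-flat on $\B_{R_0r}$, and a uniform limit there of smooth metrics satisfying the NEC. Then, for every unit vector $e\in\R^{n-1}$, there is a local horizon $\{t=\varphi\}$ in $Q_r$ with $|\varphi(x)-e\cdot x|\leq\sigma r$.

In particular, if $g$ satisfies $\NC^0$ at $z$, this conclusion holds in a chart centred at $z$ for all small $r$ and all $e$.
\end{theorem}

\begin{proof}
After a dilation and a rotation, $r=1$ and $e\cdot x=x_1$. The approximating metrics $g_j$ are eventually $\eps$-flat, so they have local horizons $H_j=\{t=\varphi_j\}$ as in Proposition~\ref{P:smooth}. Along a subsequence, $\varphi_j\to\varphi$ uniformly and $\nabla\varphi_j\to\nabla\varphi$ weakly$^*$ in $L^\infty$.

The integrand in (H3) is affine in $\nabla\varphi_j$, and its coefficients converge uniformly. So (H3) passes to the limit.

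A $g$-timelike curve joining two points of the limit graph could be perturbed, for large $j$, to a $g_j$-timelike curve joining two points of $H_j$. This gives (H1).

The generators of $H_j$, parameterized by $t$, are uniformly Lipschitz. Their uniform limits are $g$-causal, since the causal cones are convex and converge uniformly. This gives (H2).
\end{proof}

\section{From focusing to inextendibility}\label{S:focus}

\begin{theorem}\label{T:focus}
Let $M$ be globally hyperbolic, and let $\tM$ be a continuous extension satisfying $\NC^0$ at $z\in\partial^+M$. Then every neighbourhood of $z$ contains an affinely parameterized null geodesic $c:[0,\lambda_*)\to M$ such that:
\begin{itemize}
\item $c$ converges to a point of $\partial^+M$ and has no conjugate points;
\item the light cone of $c(0)$ has non-negative expansion at $c(\lambda)$, for every $\lambda\in(0,\lambda_*)$.
\end{itemize}
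\end{theorem}

\begin{proof}
Take $D$ and $\Gamma$ from Lemma~\ref{L:chart}. The condition $\NC^0$ is open, so by Rademacher's theorem we may assume that $\Gamma$ has a tangent hyperplane at $z$. In a centred chart, $r^{-1}D$ then converges as $r\to0$ to a half-space $\{\omega<0\}$, where $\omega\neq0$ is a linear form. By (D3), $\omega(\partial_t)\geq0$. Hence $\omega(1,e)>0$ for some unit vector $e$.

Let $H$ be the local horizon of Theorem~\ref{T:horizon}, and follow the curve given by (H2) from the point over $x=-re/2$. Along it $|t-e\cdot x|\leq\sigma r$, and the spatial speed is at most $\kappa$. So it stays within distance $C\sqrt{\sigma+\eps}\,r$ of the line $\R(1,e)$. If $\sigma$ and then $r$ are small, the curve starts in $D$, reaches $\{t=r/2\}$ inside $Q_r$, and is outside $\overline D$ at that time.

Let $c$ be the part of the curve before it first meets $\Gamma$. It is an achronal causal curve in the smooth spacetime $D\cap Q_r$. After reparameterization it is therefore a null geodesic without conjugate points.

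Near $c(\lambda)$, the light cone of $c(0)$ is a smooth null hypersurface, and its points lie in the causal future of $c(0)$ in $D\cap Q_r$. None of them is strictly below $H$. Otherwise, adding a short vertical segment, we would find a point of $H$ in the chronological future of $c(0)$. Lemma~\ref{L:comp} now gives the claim.
\end{proof}

\begin{corollary}\label{C:Ric}
Let $M$ be globally hyperbolic. Suppose that every future-inextendible null geodesic $c:[0,\lambda_*)\to M$ satisfies
\[
\limsup_{\lambda\to\lambda_*}\int_0^\lambda\Ric(\dot c,\dot c)=+\infty .
\]
Then no continuous extension of $M$ satisfies $\NC^0$ at a point of $\partial^+M$.
\end{corollary}

\begin{proof}
Along the geodesic of Theorem~\ref{T:focus}, \eqref{eq:Ray} gives $\int_{\lambda_1}^\lambda\Ric(\dot c,\dot c)\leq\theta(\lambda_1)$ whenever $0<\lambda_1<\lambda<\lambda_*$.
\end{proof}

\section{Weak null singularities}\label{S:wns}

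Theorem~\ref{T:focus} produces a single geodesic, whereas in vacuum the blow-up is usually known only on average. In this section we use the whole horizon.

\subsection{The setting}\label{SS:setting}
Let $M$ be globally hyperbolic, and let $S$ be a closed $m$-manifold. Suppose that $M$ contains a closed, causally convex subset
\[
O=[u_0,u_1]\times[v_0,0)\times S,
\]
with coordinates $(u,v,\vartheta)$, on which the NEC holds and
\[
g=-2\Omega^2(\de u\otimes\de v+\de v\otimes\de u)+\gamma_{AB}(\de\vartheta^A-b^A\de v)\otimes(\de\vartheta^B-b^B\de v).
\]
The null vector fields $\ul\ell:=\partial_u$ and $\ell:=\partial_v+b$ are taken to be future-directed.

From now on, $\chi$ and $\ul\chi$ are the second fundamental forms of the copies of $S$ with respect to $\ell$ and $\ul\ell$, and $\theta$ and $\ul\theta$ are their traces. The commutator $Z:=[\ul\ell,\ell]=\partial_ub$ is tangent to $S$. Norms, the gradient $\nabla$ and the area element $\de A$ refer to $\gamma$. We assume:
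\begin{enumerate}[label=(W\arabic*)]
\item $\Omega^{\pm1}$, $|\nabla\Omega|$, $|b|$ and $|Z|$ are bounded, and $\gamma$ is uniformly equivalent to a fixed metric on $S$;
\item $|\chi|\leq f(v)$ and $|\ul\chi|+|\partial_u\Omega|\leq\ul f(u)$, for integrable functions $f$ and $\ul f$;
\item $\displaystyle\sup_v\int_{u_0}^{u_1}\!\!\int_S|\partial_u\theta+\ul\theta\,\theta|\,\de A\,\de u<\infty$.
\end{enumerate}
Bounds of the type (W1) and (W2) are also used in~\cite{Sb24}. In vacuum, (W3) involves only quantities which stay regular; see~\eqref{eq:vac}.

Let $\overline O:=[u_0,u_1]\times[v_0,0]\times S$, with a product Riemannian metric $h$, and let $\mathcal N:=(u_0,u_1)\times\{0\}\times S$.

\begin{definition}\label{D:cross}
A continuous extension $\tM$ \emph{crosses $\mathcal N$ at $q\in\mathcal N$} if there is a smooth timelike curve $\beta:[-1,0]\to\tM$ with $\beta([-1,0))\subset O$, such that $\beta(s)\to q$ in $\overline O$ as $s\to0$. We call $z:=\beta(0)$ the \emph{crossing point}.
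\end{definition}

Since $O$ is closed in $M$, the crossing point belongs to $\partial^+M$. The curve is required to be timelike at its endpoint, as in the definition of $\partial^+M$. This is more than is asked in~\cite{Sb24,CS2}, where the curve only needs to have a limit.

\begin{theorem}\label{T:main}
Assume \textup{(W1)--(W3)}. Let a continuous extension cross $\mathcal N$ at $q=(u_*,0,\vartheta_*)$ and satisfy $\NC^0$ at the crossing point. Then $\vartheta_*$ has a neighbourhood $S_*\subset S$ such that
\begin{equation}\label{eq:main}
\sup_{u,v}\int_{S_*}|\theta|\,\de A<\infty,\qquad\sup_u\int_{v_0}^0\!\int_{S_*}\big(|\chi|^2+\Ric(\ell,\ell)\big)\,\de A\,\de v<\infty .
\end{equation}
\end{theorem}

Throughout the section, $C$ denotes a constant whose value may change from line to line.

\subsection{Comparison of the two boundaries}
We first show that a full neighbourhood of $q$ in $O$ is visible in the chart of the extension. In dimension $1+1$, questions of this kind are treated in~\cite{CS1}. No energy condition is needed here.

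A causal vector $V=\dot u\,\ul\ell+\dot v\,\ell+V^S$, with $V^S$ tangent to $S$, satisfies $|V^S|^2\leq4\Omega^2\dot u\dot v$. Hence, by (W1), a future causal vector satisfies
\begin{equation}\label{eq:length}
C^{-1}(\dot u+\dot v)\leq|V|_h\leq C(\dot u+\dot v).
\end{equation}
The next lemma is the energy estimate of~\cite[Section~3.1]{Sb24}.

\begin{lemma}\label{L:geo}
A unit-speed timelike geodesic segment $c$ in $O$, of length $\tau$, satisfies $|\dot c|_h\leq C/\tau$, with $C$ independent of $c$.
\end{lemma}

\begin{proof}
Let $X:=\ul\ell+\Omega^{-2}\ell$, and put $\mathcal E:=-g(X,\dot c)=2\Omega^2\dot v+2\dot u$. Writing $V=\dot c$, we have $-2\dot{\mathcal E}=(\mathcal L_Xg)(V,V)$, and this equals
\begin{multline*}
2\ul\chi(V^S,V^S)-4\dot u\dot v\,\partial_u\Omega^2-2\dot v\,g(Z,V^S)\\
+\Omega^{-2}\big[2\chi(V^S,V^S)+2\dot u\,g(Z,V^S)+4\dot u\,(\dot u\,\partial_u+V^S)\Omega^2\big].
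\end{multline*}
Therefore $|\dot{\mathcal E}|\leq C\mathcal E\,[(1+f)\dot v+(1+\ul f)\dot u]$, and $\mathcal E$ varies by a bounded factor along $c$. The integral of $\mathcal E$ along $c$ is bounded, so $\mathcal E\leq C/\tau$. We conclude by~\eqref{eq:length}.
\end{proof}

Fix $U$, $D$ and $\Gamma$ as in Lemma~\ref{L:chart}, for the crossing point $z$.

\begin{lemma}\label{L:seq}
Let $z'\in\Gamma$ be the endpoint of a smooth timelike curve $\beta$ which otherwise lies in $O$, and which converges in $\overline O$ to $q'\in\mathcal N$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item points of $D$ tending to $z'$ eventually lie in $O$, and tend to $q'$;
\item points of $O$ tending to $q'$ eventually lie in $D$, and tend to $z'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in a chart centred at $z'$. For small $r$, the metric is $\eps$-flat on $\B_{300r}\subset U$, where $\eps=\eps(r)\to0$ as $r\to0$.

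Put $p_s:=(-s,0)$. By (D2) and (D3), each point of $\beta$ near $z'$ precedes $p_s$ in $D$ for all small $s$, and each such $p_s$ precedes the late points of $\beta$. By causal convexity and~\eqref{eq:length}, $p_s\in O$ for small $s$, and $p_s\to q'$.

Let $D_r:=D\cap\{|t|+|x|/2<100r\}$. The functions $t\pm|x|/2$ increase along causal curves, diamonds of $M$ are compact, and $\overline D\cap U\cap M=D$. So the diamonds of $D_r$ are relatively compact in $D_r$. As $t$ is a time function with timelike gradient, $D_r$ is globally hyperbolic.

For $p\in\{p_r,p_{2r}\}$, let $\tau_p$ be the time separation from $p$ in $D_r$. It is continuous, and locally Lipschitz where it is positive (see, e.g.,~\cite{McC20}). At a point of differentiability with $\tau_p>0$, its gradient is minus the final velocity of a maximizing unit-speed geodesic from $p$. If the point is in $O$, so is the geodesic. A unit timelike vector $T$ and a future causal vector $V$ satisfy $|g(T,V)|\geq|V|_h/(C|T|_h)$, by (W1). Lemma~\ref{L:geo} thus gives, almost everywhere on $\{\tau_p>0\}\cap O$,
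\begin{equation}\label{eq:tau}
|\de(\tau_p^2)|_h\leq C,\qquad V(\log\tau_p)\geq C^{-1}V(u+v)\quad\text{for future causal }V,
\end{equation}
with $C$ independent of $r$. Since $\tau_p$ is locally Lipschitz, these bounds can be integrated along curves in the interior of this set.

\smallskip
(i) Let $s:=\eps r$, and let $p'\in D$ satisfy $|p'|<s/10$. The segment from $p_s$ to $p'$ is timelike, so it lies in $D_r$. By $\eps$-flatness,
\[
(1-\eps)^{3/2}r\leq\tau_{p_r}\leq(1+\eps)^{3/2}r
\]
on this segment. By~\eqref{eq:tau}, $u+v$ increases by at most $C\eps$ as long as the segment is in $O$. It can leave $O$ only through $\{u=u_1\}$, and for small $r$ it therefore does not. So $p'\in O$, and $d_h(p',q')\leq C\eps+d_h(p_s,q')$. The right-hand side tends to zero with $r$.

\smallskip
(ii) Consider the open set
\[
E:=\{p'\in D_r:\ \tau_{p_r}(p')>r/2,\ \tau_{p_{2r}}(p')<4r\}.
\]
A point of $I^+(p_r,D_r)$ with $t=11r$ has $|x|\leq12\kappa r$. For small $r$, the segment joining $p_{2r}$ to this point is timelike and longer than $4r$, because $13^2-12^2>4^2$. Hence
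\[
E\subset\{|t|\leq11r,\ |x|\leq12\kappa r\}.
\]
In particular, every limit point of $E$ in $M$ belongs to $D_r$.

For $s<r/10$ we have $\tau_{p_r}(p_s)\geq0.8r$ and $\tau_{p_{2r}}(p_s)\leq3r$. Consider a path in the interior of $O$, starting at $p_s$, of $h$-length at most $r^2/(10C)$. While it stays in $E$, both $\tau_{p_r}^2$ and $\tau_{p_{2r}}^2$ change by at most $r^2/10$, by~\eqref{eq:tau}. A first point of the path outside $E$ would lie in $D_r$ and satisfy the inequalities defining $E$. So the path stays in $E$.

The bound on the length does not depend on $s$. Letting $s\to0$, we find that $E$ contains all points of $O$ close enough to $q'$. As $r$ is arbitrarily small, (ii) follows.
\end{proof}

\begin{proposition}\label{P:j}
There are a neighbourhood $\mathcal V$ of $q$ in $\overline O$ and a continuous injective map $j:\mathcal V\to D\cup\Gamma$ which is the identity on $\mathcal V\cap O$ and sends $q$ to $z$.
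\end{proposition}

\begin{proof}
By Lemma~\ref{L:seq}(i) at $z$, the points of $D$ near $z$ lie in $O$ and are close to $q$. Let $z'\in\Gamma$ be close to $z$. A short vertical segment ending at $z'$ then lies in $O$, and by~\eqref{eq:length} it converges in $\overline O$. The limit $\Phi(z')$ is not in $M$, so it is in $\mathcal N$. Lemma~\ref{L:seq} therefore applies to $z'$ and $\Phi(z')$. By part (ii), $\Phi$ is injective.

Let $q'\in\mathcal N$ be close to $q$, and take points of $O$ tending to $q'$. By (ii) at $z$, they lie in $D$ and are close to $z$. So a subsequence converges in $\tM$ to a point $z'\in D\cup\Gamma$ close to $z$. They have no limit in $M$, so $z'\in\Gamma$, and (i) gives $\Phi(z')=q'$.

Define $j:=\Phi^{-1}$ on $\mathcal N$ near $q$, and let $j$ be the identity on $O$. This map is injective. It is continuous by (ii) and a diagonal argument.
\end{proof}

\subsection{An estimate for the expansion}
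We now show that a horizon which passes through $\mathcal N$ bounds $\theta$ in $L^1$. The estimate is linear, and does not require the horizon to be uniformly transversal to $\mathcal N$.

\begin{proposition}\label{P:estimate}
Let $S'\subset S$ be open and $W:=(u_-,u_+)\times(v_1,0)\times S'\subset O$. Let $F:W\to[0,1]$ be locally of bounded variation, with $F=1$ near $\{u=u_-\}$ and $F=0$ near $\{u=u_+\}$. Assume that $VF\leq0$ for every smooth future causal vector field $V$, and that $\Box_gF\geq0$. Then, for every $S''\Subset S'$,
\[
\sup_{v_1<v<0}\ \int_{S''}\inf_{u_-<u<u_+}|\theta|\;\de\vartheta<\infty,
\]
where $\de\vartheta$ is a fixed smooth measure on $S$.
\end{proposition}

\begin{proof}
Put $\mm:=\de A\,\de u\,\de v$, so that $\vol_g=2\Omega^2\mm$. The divergences of $\ell$ and $\ul\ell$ with respect to $\mm$ are $\theta$ and $\ul\theta$. Consider the measures
\[
\mu:=-(\ul\ell F)\,\mm\geq0,\qquad\nu:=-(\ell F)\,\mm\geq0,\qquad\varpi:=\Omega\,(\nabla F)\,\mm .
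\]
Since $\de F$ is causal, their densities with respect to a dominating measure satisfy $|\varpi|^2\leq\mu\nu$.

Let $0\leq\psi\in C^1_c(W)$. The inequality $\Box_gF\geq0$ reads
\[
\int\ell\psi\,\de\mu+\int\partial_u\psi\,\de\nu+2\int\Omega\nabla\psi\cdot\de\varpi\leq0 .
\]
Testing the identity $ZF=\ul\ell\ell F-\ell\ul\ell F$ against $\psi\,\mm$ gives
\[
\int\Omega^{-1}\psi\,Z\cdot\de\varpi=\int(\partial_u\psi+\ul\theta\psi)\,\de\nu-\int(\ell\psi+\theta\psi)\,\de\mu .
\]
We eliminate $\int\ell\psi\,\de\mu$ between these two relations:
\begin{equation}\label{eq:key}
-\int\theta\psi\,\de\mu+\int(2\partial_u\psi+\ul\theta\psi)\,\de\nu\leq\int\big(\Omega^{-1}\psi Z-2\Omega\nabla\psi\big)\cdot\de\varpi .
\end{equation}
No $v$-derivative of $\psi$ is left. As $\de F$ vanishes near $\{u=u_\pm\}$, the function $\psi$ need not vanish there.

Take $0\leq\zeta\in C^1_c((v_1,0))$, and fix $k\in C_c^1(S';[0,1])$ equal to $1$ on $S''$. Put
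\[
\psi:=\zeta(v)\,e^{P(u)}k(\vartheta)^2,\qquad P(u):=\int_{u_-}^u\Big(1+\max_{\supp\zeta\times S}|\ul\theta(u',\cdot,\cdot)|\Big)\de u' .
\]
By (W2), $0\leq P\leq C$ independently of $\zeta$. Moreover $2\partial_u\psi+\ul\theta\psi\geq\psi$. By (W1) and $|\varpi|^2\leq\mu\nu$, the right-hand side of~\eqref{eq:key} is at most
\[
C\int\zeta e^Pk\,\de|\varpi|\leq\int\psi\,\de\nu+C\int\zeta\,\de\mu .
\]
Hence $-\int\theta\psi\,\de\mu\leq C\int\zeta\,\de\mu$.

The field $\Omega^{-2}\ell$ is geodesic, being a multiple of the gradient of the optical function $u$. So~\eqref{eq:Ray} gives
\begin{equation}\label{eq:Ray2}
\ell(\Omega^{-2}\theta)=-\Omega^{-2}\big(|\chi|^2+\Ric(\ell,\ell)\big)\leq0 .
\end{equation}
As $O\cap\{v=v_0\}$ is compact, $\theta$ is bounded above on $O$. Therefore $\int|\theta|\psi\,\de\mu\leq C\int\zeta\,\de\mu$.

On almost every $u$-line, $F$ decreases from $1$ to $0$. So the marginal of $\mu$ in $(v,\vartheta)$ is comparable to $\de v\,\de\vartheta$, and
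\[
\int\zeta(v)\int_{S''}\inf_u|\theta|\,\de\vartheta\,\de v\leq C\int\zeta(v)\,\de v .
\]
Since $\zeta$ is arbitrary and the inner integral is continuous in $v$, the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}

\noindent
\textbf{Step 1.} Placing a horizon across $\mathcal N$.

Work in a chart centred at $z$, and put $c(u):=j(u,0,\vartheta_*)$, with $j$ from Proposition~\ref{P:j}. This is an injective curve through $z$. It is the limit, as $v\to0$, of the causal curves $u\mapsto(u,v,\vartheta_*)$. So, near $z$, its increments satisfy $|\Delta x|\leq\kappa\,\Delta t$, and $t$ is strictly increasing along it.

For small $r$ there are thus $u_-<u_*<u_+$ with $c(u_\pm)=(\pm r/4,x_\pm)$ and $c([u_-,u_+])\subset Q_r$. Since $n-1\geq2$, there is a unit vector $e$ with $e\cdot x_-=0$ and $e\cdot x_+\leq0$. Theorem~\ref{T:horizon}, with $\sigma=1/8$, gives a local horizon $\{t=\varphi\}$ in $Q_r$. The point $c(u_-)$ lies strictly below it, and $c(u_+)$ strictly above.

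By continuity of $j$, there are $v_1<0$ and a neighbourhood $S'$ of $\vartheta_*$ such that
\[
W:=(u_-,u_+)\times(v_1,0)\times S'\subset D\cap Q_r,
\]
and such that $F:=\mathbf 1_{\{t<\varphi\}}$ equals $1$ near $\{u=u_-\}$ and $0$ near $\{u=u_+\}$. By (H1), (H3) and~\eqref{eq:dF}, Proposition~\ref{P:estimate} applies to $F$. Fix a neighbourhood $S''\Subset S'$ of $\vartheta_*$.

\smallskip\noindent
\textbf{Step 2.} The bound on $\theta$.

We have $\partial_u(\theta\,\de A)=(\partial_u\theta+\ul\theta\,\theta)\,\de A$. Hence, for every $(v,\vartheta)$,
\[
\sup_{u_0\leq u\leq u_1}|\theta|\leq C\inf_{u_-<u<u_+}|\theta|+C\int_{u_0}^{u_1}|\partial_u\theta+\ul\theta\,\theta|\,\de u .
\]
By Proposition~\ref{P:estimate} and (W3), $\int_{S''}|\theta|\,\de A\leq C$ for all $u$ and all $v>v_1$. For $v\leq v_1$ the same holds by compactness.

\smallskip\noindent
\textbf{Step 3.} The bound on $\chi$.

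Take $0\leq k\in C_c^1(S'')$, equal to $1$ on a neighbourhood $S_*$ of $\vartheta_*$. For fixed $u$, \eqref{eq:Ray2} gives
\[
\frac{\de}{\de v}\int_Sk\,\Omega^{-2}\theta\,\de A=-\int_Sk\,\Omega^{-2}\big(|\chi|^2+\Ric(\ell,\ell)\big)\de A+\int_S\Omega^{-2}\theta\,(\ell k+k\theta)\,\de A .
\]
By Step~2, the integral on the left is bounded. By Step~2, (W1) and (W2), the last term is at most $C(1+f(v))$, which is integrable. Integrating in $v$ gives~\eqref{eq:main}.\qed

\section{Applications}\label{S:appl}

\subsection{Vacuum weak null singularities}
Let $n=4$, let $\eta$ and $\ul\eta$ be the usual torsion one-forms of the double null foliation, and let $\mathcal K$ be the Gauss curvature of $\gamma$. Then $\eta+\ul\eta=2\nabla\log\Omega$ and $|Z|=2\Omega^2|\eta-\ul\eta|$. In vacuum, the null structure equations and the Gauss equation (see~\cite[Chapter~1]{Chr}) give
\begin{equation}\label{eq:vac}
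\partial_u\theta+\ul\theta\,\theta=2\Omega^2\big(\dive\eta+|\eta|^2-\mathcal K\big).
\end{equation}

Suppose that $\Omega^{\pm1}$, $\eta$ and $\ul\eta$ are bounded, that (W2) holds, and that $\nabla\eta$ and $\mathcal K$ are uniformly bounded in $L^2(S)$. Then (W3) follows from~\eqref{eq:vac}. To get (W1), transport the angular coordinates first along $\ell$ in $\{u=u_0\}$, and then along $\ul\ell$. In these coordinates $\partial_v\gamma=2\chi$ and $b=0$ on $\{u=u_0\}$, while $\partial_u\gamma=2\ul\chi$ and $\partial_ub=Z$ everywhere. So (W1) holds.

Luk~\cite[Theorems~2--4]{Luk} solves the vacuum equations on $(0,u_*)\times(0,\ul u_*)\times\mathbb S^2$, for a class of singular characteristic data without symmetry. His a priori estimates include the bounds just listed, with $v=\ul u-\ul u_*$, and the metric extends continuously across $\{\ul u=\ul u_*\}$. Suppose that the initial shear is not square integrable along almost every outgoing generator. The proof of his Theorem~4 then shows that $|\chi|^2$ is not integrable near any point of $\{\ul u=\ul u_*\}$. Theorem~\ref{T:main} gives the following.

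\begin{corollary}\label{C:Luk}
For these vacuum spacetimes, no continuous extension which crosses $\{\ul u=\ul u_*,\ 0<u<u_*\}$ satisfies $\NC^0$ at the crossing point.
\end{corollary}

\subsection{Generic charged black holes}
Luk--Oh~\cite{LO1,LO2} study two-ended, spherically symmetric solutions of the Einstein--Maxwell--real scalar field system with non-zero charge $\mathbf e$. Let $r$ be the area radius and $\phi$ the scalar field. We use the following facts from~\cite[Section~5]{LO1}, together with the genericity result of~\cite{LO2}. They concern a branch $\{v=0\}$ of the Cauchy horizon, without its future endpoint, in suitable double null coordinates.
\begin{itemize}
\item $\Omega$ and $r$ extend to $\{v=0\}$ as continuous positive functions.
\item On every sufficiently early outgoing ray $\{u=u_0\}$, $\partial_vr$ and $\partial_v\phi$ are integrable up to $v=0$.
\item For generic data, $\partial_v\phi$ is not square integrable on these rays.
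\end{itemize}

\begin{corollary}\label{C:LO}
For the generic solutions of Luk--Oh, no continuous extension which crosses such a branch of the Cauchy horizon satisfies $\NC^0$ at the crossing point. The extension is not assumed to be spherically symmetric.
\end{corollary}

\begin{proof}
Choose $O$ with $u_0$ as above and $u_1$ beyond the point being crossed. The NEC holds, and so does (W1), with $b=Z=0$. In our normalization the field equations include
\begin{gather*}
\partial_u\partial_v(r^2)=-2\Omega^2(1-\mathbf e^2/r^2),\qquad\partial_u(r\partial_v\phi)=-\partial_vr\,\partial_u\phi,\qquad\partial_v(r\partial_u\phi)=-\partial_ur\,\partial_v\phi,\\
\partial_u\partial_v\log\Omega=-\partial_u\phi\,\partial_v\phi+r^{-2}\partial_ur\,\partial_vr+\Omega^2(r^{-2}-2\mathbf e^2r^{-4}).
\end{gather*}
The first equation gives (W3). It also shows that $\partial_ur$ is bounded, and that $\sup_u|\partial_vr|$ is integrable in $v$. By the next two equations and Gronwall's lemma, $\partial_u\phi$ is bounded and $\sup_u|\partial_v\phi|$ is integrable. By the last one, $\partial_u\Omega$ is bounded. So (W2) holds.

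Finally $\Ric(\ell,\ell)=2(\partial_v\phi)^2$, so~\eqref{eq:main} fails at $u=u_0$.
\end{proof}

\subsection{Rotating black holes}
Dafermos--Luk~\cite{DL} construct the interior of a vacuum black hole settling down to a rotating subextremal Kerr solution, up to a piece $\mathcal{CH}^+$ of Cauchy horizon. Let $\ul u$ be their advanced time, and $\kappa_->0$ the surface gravity of the inner horizon. Put $v:=-(2\kappa_-)^{-1}e^{-2\kappa_-\ul u}$. In the resulting coordinates the metric extends continuously to $\mathcal{CH}^+=\{v=0\}$. On compact $u$-intervals, their estimates include the bounds listed after~\eqref{eq:vac}; see also~\cite[Sections~2 and~3]{Sb24}.

Let $\chi_*:=e^{-2\kappa_-\ul u}\chi$ be the second fundamental form normalized with respect to $\ul u$. Let $\alpha$ be the tidal operator of the geodesic field $\Omega^{-2}\ell$.

\begin{corollary}\label{C:Kerr}
Suppose that a continuous extension of one of these spacetimes crosses $\mathcal{CH}^+$ at $q$ and satisfies $\NC^0$ at the crossing point. Then, on a neighbourhood $\mathcal V$ of $q$,
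\[
\int_{\mathcal V}e^{2\kappa_-\ul u}\,|\chi_*|^2\,\de A\,\de u\,\de\ul u<\infty .
\]
Moreover, let $\Xi$ be a bounded symmetric two-tensor tangent to $S$ and supported in $\mathcal V$, whose projected derivative satisfies $|\nabla_\ell\Xi|\leq C(1+|\chi|)$. Then the function
\[
\mathcal A(v):=\int_{\{v'<v\}}\langle\alpha,\Xi\rangle\,\de\vol_g
\]
is square integrable near $v=0$.
\end{corollary}

\begin{proof}
The first claim is~\eqref{eq:main} after a change of variable. For the second, differentiate $\int\langle\Omega^{-2}\chi,\Xi\rangle\,\de A\,\de u$ in $v$, and use the Riccati equation in~\eqref{eq:Ray}. All terms other than the one containing $\alpha$ are bounded by $C(1+|\chi|^2)$, so they are integrable. Hence $\mathcal A(v)=-2\int\langle\Omega^{-2}\chi,\Xi\rangle\,\de A\,\de u+O(1)$, which is square integrable.
\end{proof}

\begin{remark}
The Lipschitz criterion of~\cite{Sb24} asks, roughly, that integrals like $\mathcal A$ be unbounded. To exclude $\NC^0$ extensions it is enough that $\mathcal A\notin L^2$. The lower bounds on the curvature in~\cite{Gur,LS} are polynomial in $\ul u$. This corresponds to $|\mathcal A|$ of size $|v|^{-1}$ up to logarithms, far above the threshold $|v|^{-1/2}$. We have not rederived their estimates in the form needed here, and so we make no claim for generic rotating black holes.
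\end{remark}

We close with two examples.

\begin{example}[Sharpness]\label{E:wave}
For $\beta\in(0,1)$ and $v<0$ close to $0$, consider on $\R_u\times\{v<0\}\times\mathbb T^2$ the plane wave
\[
g=-2(\de u\otimes\de v+\de v\otimes\de u)+a(v)^2\big(e^{2s(v)}\de y_1^2+e^{-2s(v)}\de y_2^2\big),\qquad s(v)=|v|^\beta .
\]
It is vacuum when $a''=-(s')^2a$. Since $|v|(s')^2$ is integrable, this equation has a solution with $a'\in L^1$ and with a positive limit at $v=0$. So the metric extends continuously, and (W1)--(W3) hold. The eigenvalues of $\chi$ are $a'/a\pm s'$.

If $\beta\leq1/2$, then $\chi\notin L^2$, and no extension crossing $\{v=0\}$ satisfies $\NC^0$ at the crossing point.

If $\beta>1/2$, set $s=0$ for $v\geq0$, approximate $s$ in $W^{1,2}$ by smooth functions, and solve for $a$. This gives smooth vacuum metrics which converge uniformly near $\{v=0\}$ to an extension. Thus $L^2$ in Theorem~\ref{T:main} cannot be replaced by $L^p$ for any $p>2$.
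\end{example}

\begin{example}[A spacelike singularity]
Let $g=-\de t^2+a(t)^2|\de x|^2$ on $(-1,0)\times\R^{n-1}$, with $a(t)=1+\sqrt{-t}$. This metric satisfies the NEC and extends continuously across $\{t=0\}$. Along a null geodesic normalized by $\dot t=1/a$, we have $\Ric(\dot c,\dot c)\,\de\lambda=-m\,(\log a)''a^{-1}\de t$, and the integral of this diverges at $t=0$. By Corollary~\ref{C:Ric}, no continuous extension satisfies $\NC^0$ at any point of the future boundary.
\end{example}

\end{document}
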